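\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\supp{\operatorname{supp}}
\def\ind{\mathbf{1}}

\title{Stochastic analysis of the trade-off between time and memory for majority in population protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A population protocol is a system of $n$ anonymous agents with $s$ states, which meet in random pairs and update their states. In the majority problem, the agents must find which of two initial opinions is the more frequent. Known lower bounds on the running time that exceed $\log n$ apply only to protocols that never err. We prove that every protocol which finds the majority with probability $2/3$ needs time $\Omega(\log n+\log^2n/s)$. The protocol may depend arbitrarily on $n$ and may use leaders. The bound persists when the initial gap is promised to be at least $n^{1/2-\varepsilon}$, and the exponent $1/2$ is sharp. For every $s$ above a constant, we also construct a protocol with one leader that runs in time $O(\log n+\log^2n/s)$. This determines the time--memory trade-off for protocols with a leader. The lower bound rests on a method from adaptive dynamics, in which subpopulation sizes are followed as powers of $n$ on the time scale $\log n$. We show that a perturbation of the initial condition can be hidden in subpopulations with large exponents, and that it grows by a factor at most $2^s$ in each phase of length proportional to $\log n$.
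\end{abstract}

\noindent Keywords: population protocols, exact majority, time--space trade-off, stochastic reaction networks, logarithmic scale, large population approximation.

\section{Introduction and presentation of the model}

Population protocols \cite{AADFP} model computation in a well-mixed population of agents with very little memory, such as sensors or molecules. Their standard benchmark is the majority problem. Each agent starts with an opinion $+$ or $-$, and all must learn the sign of the \emph{gap}, which is the number of $+$ minus the number of $-$. The two resources are the number $s$ of states and the time, one unit of which represents about $n$ interactions.

When the gap is much larger than $\sqrt n\log n$, three states and time $O(\log n)$ suffice \cite{AAEmaj}. Small gaps seem more costly. With a constant number of states and a small probability of error, the best known times are $O(\log^2n)$ with a leader \cite{AAElead} and $O(\log^3n)$ without \cite{KU}. Berenbrink et al.\ \cite{BEFKKR} obtained time $O(\log^2n/\log s)$ with $O(s+\log\log n)$ states. Doty et al.\ \cite{DEGSSU} reached time $O(\log n)$ with $O(\log n)$ states and no error.

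The known lower bounds are of a different nature. They concern \emph{stabilization}, the time needed to reach a configuration from which no sequence of interactions can change the output. Stabilization in polylogarithmic time requires $\Omega(\log\log n)$ states \cite{AAEGR}, and $\Omega(\log n)$ states under the assumptions of monotonicity and output dominance \cite{AAG}. The proofs construct one wrong execution, which may be extremely unlikely. They therefore say nothing about protocols that are allowed to err, and such protocols do use fewer states \cite{BEFKKR,KU}. To our knowledge, the only lower bound available for them is $\Omega(\log n)$. In particular, it was not known whether a constant number of states suffices to find the majority in time $O(\log n)$. We answer this question negatively and give the dependence on $s$.

\medskip
Let us describe the model. Let $S$ be a set of $s$ states. A configuration is an element of $E_n=\{x\in\mathbb N^S:\sum_ax_a=n\}$, where $x_a$ counts the agents in state $a$. The population $X(t)$ evolves as follows.
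\begin{itemize}
\item Each ordered pair of distinct agents (initiator, responder) interacts at rate $1/n$, independently of the other pairs.
\item If their states are $(a,b)$, they move to $(a',b')$ with probability $p_r$, where $r=(a,b,a',b')$. We call $r$ a \emph{reaction}, with reactants $a,b$ and products $a',b'$.
\end{itemize}
The set $S$ and the probabilities $p_r$ may depend on $n$ in any way. Reaction $r$ fires at rate $\lambda_r(x)$ and adds $\zeta_r$ to the configuration, where
\[
\lambda_r(x)=p_r\,\frac{x_a(x_b-\ind_{a=b})}{n},\qquad \zeta_r=e_{a'}+e_{b'}-e_a-e_b
\]
and $(e_a)$ is the canonical basis. There are at most $s^4$ reactions, and $\lambda_r(x)\le x_a\wedge x_b$. We write $P_tf(x)=\E_xf(X(t))$. Logarithms are natural and $|\cdot|$ is the $\ell^1$ norm.

\medskip
Our approach is borrowed from the work of Champagnat, M\'el\'eard and Tran \cite{CMT} on bacterial evolution with gene transfer, which builds on \cite{DM}. Their idea is to follow the exponents
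\[
\beta_a(t)=\frac{\log(1+X_a(t\log n))}{\log n}
\]
of all subpopulations, including those of size $o(n)$. Exponents move at bounded speed, so the dynamics can be cut into phases of length proportional to $\log n$. Negligible subpopulations interact essentially only with the rest of the population, and hence evolve linearly.

For a general protocol we cannot hope to compute the limit of the exponents, as is done in \cite{CMT}. We use them instead to decide where the difference between two populations can be hidden. The algebraic step of our proof is a variant of the transition ordering lemma of Chen, Cummings, Doty and Soloveichik \cite{CCDS,DS}. There it serves to build a single execution. Here it is applied in every phase and combined with total variation estimates, which is what allows us to treat protocols with errors.

The results are stated in Section~\ref{sec:main} and illustrated in Section~\ref{sec:ex}. Theorems~\ref{thm:sens} and~\ref{thm:upper} are proved in Sections~\ref{sec:low} and~\ref{sec:up}. Appendix~\ref{app:A} contains three lemmas valid for all protocols, and Appendix~\ref{app:B} studies the amplifier used in the upper bound.

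\section{Main results}\label{sec:main}

\subsection{Sensitivity to the initial condition}

We call a function $f:E_n\to[0,1]$ \emph{admissible} if
\[
|f(y+e_a-e_b)-f(y)|\le n^{-1/2}\qquad\text{whenever }y_a,y_b\ge\sqrt n .
\]
The fraction of agents with a given output is admissible. So is any function of the set of occupied states, for example the indicator that all agents, or the leader, have a given output.

\begin{thm}\label{thm:sens}
For every $\delta\in(0,1/8)$ there is $n_0(\delta)$ such that the following holds for all $n\ge n_0(\delta)$ and every protocol with $s$ states. Let $f$ be admissible and
\begin{equation}\label{eq:T}
T\le\max\Big(\frac{\delta}{4}\log n,\ \frac{\delta^2}{8}\,\frac{\log^2n}{s}\Big).
\end{equation}
Then, for all $x\in E_n$ and $a,b\in S$ with $x_a,x_b\ge n^{1-\delta}$,
\[
|P_Tf(x+e_a-e_b)-P_Tf(x)|\le n^{-1/2+4\delta}.
\]
\end{thm}

\subsection{Time needed to find the majority}

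A majority protocol has two input states $+$ and $-$ and assigns an output in $\{+,-\}$ to each state. The initial configuration may also contain up to $n/2$ helper agents, whose states do not depend on the input. A leader is a single helper. We say that the protocol \emph{solves majority with gap $g$ at time $T$} if, for every input whose gap is at least $g$ in absolute value, a uniformly chosen agent outputs the sign of the gap at time $T$ with probability at least $2/3$. Exact majority is the case $g=1$.

\begin{cor}\label{cor:low}
For every $\varepsilon\in(0,1/2)$ there is $c_\varepsilon>0$ such that, for $n$ large enough, any protocol with $s$ states that solves majority with gap $g\le n^{1/2-\varepsilon}$ at time $T$ satisfies
\[
T\ge c_\varepsilon\Big(\log n+\frac{\log^2n}{s}\Big).
\]
\end{cor}

\begin{proof}
Let $\delta=\varepsilon/5$ and let $f$ be the fraction of agents with output $+$. Choose $g'\in\{g,g+1\}$ with the parity of the number of input agents. We pass from the input with gap $-g'$ to the input with gap $g'$ by changing $g'$ opinions, and both input states keep at least $n/5$ agents along the way. The values of $P_Tf$ at these two inputs differ by at least $1/3$. Under \eqref{eq:T} they would differ by at most $g'n^{-1/2+4\delta}=o(1)$. Hence \eqref{eq:T} fails.
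\end{proof}

\begin{thm}\label{thm:upper}
There are constants $s_0$ and $C$ such that, for every $s=s(n)\ge s_0$, some protocol with one leader and at most $s$ states has the following property. For every input with nonzero gap, with probability $1-o(1)$ uniformly in $s$ and in the input, all agents output the sign of the gap at all times after $C(\log n+\log^2n/s)$.
\end{thm}

The optimal time for exact majority with a leader and $s\ge s_0$ states is therefore
\[
\Theta\Big(\log n+\frac{\log^2n}{s}\Big).
\]

\begin{rem}\rm
\begin{enumerate}
\item The $O(\log^2n)$ time of \cite{AAElead} is optimal for a constant number of states. Any protocol running in time $O(\log n)$ needs $\Omega(\log n)$ states. Thus the protocol of \cite{DEGSSU} is optimal among all protocols of its speed, without any assumption of stability, monotonicity or output dominance.
\item By \cite{AAEmaj}, the exponent $1/2$ in Corollary~\ref{cor:low} cannot be increased.
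\item The same proof applies to parity, to equality, and to any predicate whose value can be changed by moving one agent between two input states of size at least $n^{1-\delta}$.
\item The constant $2/3$ can be replaced by any constant above $1/2$. The number of interactions before time $t$ is Poisson with mean $(n-1)t$. So the lower bound also holds for the usual discrete convergence time, both in probability and in expectation.
\item The lower bound covers protocols without a leader, but Theorem~\ref{thm:upper} uses one. We do not determine the optimal leaderless time when $s=o(\log n)$.
\end{enumerate}
\end{rem}

\section{Two examples}\label{sec:ex}

Before the proofs, we look at the two ways in which a perturbation can evolve. This section is not used later.

\subsection{A perturbation that is forgotten}

The protocol of \cite{AAEmaj} has states $+,-,0$ and reactions
\begin{equation}\label{eq:vote}
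(\pm,\mp)\to(\pm,0),\qquad(\pm,0)\to(\pm,\pm).
\end{equation}
Suppose that the three states have sizes of order $n$. The vector $e_+-e_-$ is the sum of two vectors $\zeta_r$ whose reactions have rates of order $n$. By Lemma~\ref{lem:forget}, changing one opinion modifies the law of $X(t)$, for $t\ge1$, by $O(n^{-1/2})$ in total variation. The mean-field equation amplifies the perturbation exponentially, but this does not help, because it amplifies the noise as well.

\subsection{A perturbation that is amplified}

Take states $a_0,\dots,a_L$ and $b$, with reactions $(a_i,b)\to(a_{i+1},a_{i+1})$ for $i<L$. Start with at most $2^{-L-1}n$ agents in $a_0$ and all the others in $b$. The sum $\sum_i2^{-i}X_{a_i}$ is conserved, and $a_0,\dots,a_{L-1}$ die out in time $O(\log n)$. The perturbation $e_{a_0}-e_b$ then becomes exactly $2^L(e_{a_L}-e_b)$.

This amplification is forced by the extinction of the states that carried the perturbation. Such an extinction takes a time of order $\log n$, and it yields a factor exponential in the number of states. The proof of Theorem~\ref{thm:sens} shows that no protocol does better.

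\section{Proof of Theorem~\ref{thm:sens}}\label{sec:low}

\subsection{Main ideas of the proof}

We compare two populations that differ by a vector $D$ supported on states with exponent close to $1$. During a phase of length at most $\frac\delta4\log n$, these exponents stay close to $1$, and the two populations can be kept at constant difference (Lemma~\ref{lem:shift}). At the end of the phase, some of these states may have declined. The reactions responsible for the decline have then fired often, and they are still fast. Adding their vectors to $D$ hardly changes the law of the future (Lemma~\ref{lem:forget}). In an intermediate step, which takes no time, we use them to move $D$ back to large subpopulations.

Throughout, $n$ is large in terms of $\delta$ only, and $C$ denotes an absolute constant. We may assume $T>0$. Set
\[
W=\frac\delta4\log n,\qquad K=\lceil T/W\rceil,\qquad w=T/K\le W,
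\]
so that $e^{4W}=n^\delta$. By \eqref{eq:T} we have $s(K-1)\le\frac\delta2\log n$. Hence $K\le\log n$, and if $K\ge2$ then $s\le\log n$ and $w\ge W/2\ge1$. For $0\le k\le K-1$, define
\[
h_k=n^{1-\delta}(4s)^{-k},\qquad d_k=2\cdot2^{sk}.
\]
Since $4s\le4^s$,
\begin{equation}\label{eq:hd}
n^{1-2\delta}\le h_k\le n^{1-\delta},\qquad d_k\le2n^{\delta/2}.
\end{equation}
We call $(x,D)\in E_n\times\mathbb Z^S$ a \emph{$k$-pair} if $\sum_aD_a=0$, $|D|\le d_k$, and $x_a\ge h_k$ for all $a\in\supp D$. Put $u_k=P_{T-kw}f$ for $0\le k\le K$, and
\[
\Phi_k=\max\big\{|u_k(x+D)-u_k(x)|:\ (x,D)\text{ is a $k$-pair}\big\}.
\]
It is enough to prove that $\Phi_0\le n^{-1/2+4\delta}$.

\subsection{Phase $k$}

Let $(x,D)$ be a $k$-pair. Let $\Omega$ be the event that every state of $\supp D$ keeps at least $h_ke^{-2w}/2$ agents during $[0,w]$. By \eqref{eq:hd}, this threshold is at least $n^{1-5\delta/2}/2$. Since $u_k=P_wu_{k+1}$, Lemma~\ref{lem:shift} gives
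\begin{equation}\label{eq:phase}
|u_k(x+D)-u_k(x)|\le\E_x\big[\,|u_{k+1}(X(w)+D)-u_{k+1}(X(w))|\,;\,\Omega\big]+n^{-1/2+2\delta}.
\end{equation}
Indeed, the error terms are at most $Cn^{\delta/2}\sqrt{\log n}\;n^{-1/2+5\delta/4}$.

For $k=K-1$ we have $u_{k+1}=f$. On $\Omega$, we pass from $X(w)$ to $X(w)+D$ by moving $|D|/2$ agents between states of size larger than $\sqrt n$. As $f$ is admissible,
\begin{equation}\label{eq:last}
\Phi_{K-1}\le n^{-1/2+\delta/2}+n^{-1/2+2\delta}.
\end{equation}

\subsection{Intermediate step $k$}

We now assume $k\le K-2$, so that $s\le\log n$. Set $m=n^{1-5\delta}$.

\begin{lem}\label{lem:transfer}
Let $(x,D)$ be a $k$-pair. With $\P_x$-probability at least $1-n^{-1/2}$, the configuration $z=X(w)$ has the following property. There are reactions $r_1,\dots,r_J$ and integers $c_1,\dots,c_J$ such that, with $D'=D+\sum_jc_j\zeta_{r_j}$:
\begin{itemize}
\item[(a)] $(z,D')$ is a $(k+1)$-pair and $\sum_j|c_j|\le d_{k+1}$;
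\item[(b)] for each $j$, $\lambda_{r_j}(z)\ge4m$, and each reactant and product of $r_j$ has at least $4m$ agents in $z$.
\end{itemize}
\end{lem}

\begin{proof}
Write $h=h_k$ and $\ell=h/(32s^4W)$. By \eqref{eq:hd} and $s\le\log n$,
\begin{equation}\label{eq:ell}
\ell\ge n^{1-3\delta}\qquad\text{and}\qquad h^2/n<\ell .
\end{equation}

\medskip\noindent\textbf{Step 1. Two likely events.}
Call a firing of $r$ at time $t$ \emph{slow} if $\lambda_r(X(t-))<\ell$. Slow firings have total intensity at most $s^4\ell$. Their number in $[0,w]$ is therefore dominated by a Poisson variable with mean $h/32$. By Chebyshev's inequality, with probability at least $1-4/h$,
\begin{itemize}
\item[(i)] there are fewer than $h/8$ slow firings in $[0,w]$.
\end{itemize}
Next, fix $r$ and consider the first time at which $\lambda_r(X)\ge\ell$. Both reactants then have at least $\ell$ agents. We apply Lemma~\ref{lem:cont} and the strong Markov property. Outside an event of probability $16e^{2W}/\ell$, both reactants keep a fraction $e^{-2W}/2$ of their size for a further time $W$. During that time $\lambda_r(X)\ge\ell e^{-4W}/8\ge4m$. Hence, with probability at least $1-16s^4n^{-1+7\delta/2}$,
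\begin{itemize}
\item[(ii)] every reaction with a non-slow firing in $[0,w]$ satisfies $\lambda_r(z)\ge4m$.
\end{itemize}
Since $\delta<1/8$, (i) and (ii) hold together with probability at least $1-n^{-1/2}$. We assume from now on that they do, and we call $r$ \emph{fast} if $\lambda_r(z)\ge4m$.

\medskip\noindent\textbf{Step 2. A declining set has a fast exit.}
Let $\Delta=\{a:z_a<h/(4s)\}$. We claim that if $B\subset\Delta$ meets $\supp D$, then some fast reaction has one reactant in $B$, while its other reactant and both its products lie outside $B$.

Let $X_B=\sum_{a\in B}X_a$. Then $X_B(0)\ge h$, $X_B(w)<h/4$, and $X_B$ has jumps of size at most $2$. Consider the period after $X_B$ drops below $h$ for the last time in $[0,w]$. It contains at least $(3h/4-2)/2\ge h/8$ firings that decrease $X_B$, each from a configuration with $X_B<h$. By (i), one of them is not slow, and by (ii) its reaction is fast. If both its reactants were in $B$, its rate at that firing would be at most $h^2/n<\ell$, a contradiction. So exactly one reactant is in $B$. Since $X_B$ decreases, no product is in $B$. This proves the claim.

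\medskip\noindent\textbf{Step 3. Elimination.}
Start from $B_1=\Delta$. As long as $B_j$ meets $\supp D$, let $r_j$ be a reaction given by Step~2 for $B_j$, let $b_j$ be its reactant in $B_j$, and set $B_{j+1}=B_j\setminus\{b_j\}$. This stops after $J\le s$ steps, and $D$ vanishes on $B_{J+1}$. By construction, $\zeta_{r_j}(b_j)=-1$ and $\zeta_{r_j}$ vanishes on $B_{j+1}$.

Set $D^{J+1}=D$ and, for $j=J,\dots,1$,
\[
c_j=D^{j+1}(b_j),\qquad D^j=D^{j+1}+c_j\zeta_{r_j}.
\]
By downward induction, $D^j$ has zero sum and vanishes on $B_j$. A vector with zero sum has no coordinate larger than half its norm, so $|c_j|\le|D^{j+1}|/2$. Therefore
\[
|D^j|\le|D^{j+1}|-|c_j|+3|c_j|\le2|D^{j+1}|.
\]
Thus $D'=D^1$ satisfies $|D'|\le2^s|D|\le d_{k+1}$, and $\sum_j|c_j|\le2^s|D|\le d_{k+1}$. Moreover $D'$ vanishes on $\Delta$, and $h/(4s)=h_{k+1}$. This gives (a).

A reactant or product of $r_j$ lies outside $B_{j+1}$. Either it lies outside $\Delta$, and then it has at least $h_{k+1}\ge4m$ agents in $z$. Or it is one of $b_1,\dots,b_j$, and then it is a reactant of a fast reaction and again has at least $4m$ agents. This gives (b).
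\end{proof}

\subsection{Conclusion}

Let $k\le K-2$ and let $(x,D)$ be a $k$-pair. Suppose that $\Omega$ and the event of Lemma~\ref{lem:transfer} both occur. We go from $z+D$ to $z+D'$ in $\sum_j|c_j|\le2n^{\delta/2}$ steps of the form $\pm\zeta_{r_j}$.

Each vector $y$ on this path differs from $z$ only at states with at least $4m$ agents, and $|y-z|\le10n^{\delta/2}=o(m)$. So $y\in E_n$, and at $y$ each $r_j$ has rate at least $m$ and products of size at least $m$. Also $u_{k+1}=P_tf$ with $t\ge w\ge1$. Lemma~\ref{lem:forget} applies to every step and yields
\[
|u_{k+1}(z+D)-u_{k+1}(z+D')|\le Cn^{\delta/2}m^{-1/2}=Cn^{-1/2+3\delta}.
\]
By (a), $|u_{k+1}(z+D')-u_{k+1}(z)|\le\Phi_{k+1}$. Inserting these bounds in \eqref{eq:phase}, we obtain
\[
\Phi_k\le\Phi_{k+1}+Cn^{-1/2+3\delta}.
\]
Together with \eqref{eq:last} and $K\le\log n$, this gives $\Phi_0\le Cn^{-1/2+3\delta}\log n\le n^{-1/2+4\delta}$. \qed

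\section{Proof of Theorem~\ref{thm:upper}}\label{sec:up}

We use three published results.
\begin{itemize}
\item[(F1)] \cite{AAElead} There is a constant $C_1$ such that an epidemic started from one agent, and passed from initiator to responder, reaches all agents within time $C_1\log n$ with probability at least $1-1/n$.
\item[(F2)] \cite{AAElead} (see also \cite{BEFKKR}) For every $A>0$ there are a constant $A'$ and a protocol with one leader and a constant number of states, the phase clock, in which the leader registers ticks. With probability $1-o(1)$, each of the first $\lceil\log^2n\rceil$ ticks occurs between $A\log n$ and $A'\log n$ time units after the previous one (or after time $0$).
\item[(F3)] \cite{AAEmaj} Start the protocol \eqref{eq:vote} from any configuration whose gap is $\omega(\sqrt n\log n)$ in absolute value. With probability $1-o(1)$, all agents hold the initial majority after time $O(\log n)$.
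\end{itemize}
The alternation of cancellation and doubling goes back to \cite{AAElead}. Rules (R1)--(R4) below are a simplified form of the splitting rules and fixed resolution clock of \cite{DEGSSU}, where they are run once with about $\log_2n$ levels. We use any number $L\le c_0\log n$ of levels, and iterate.

\subsection{The amplifier}

A \emph{work state} is either a \emph{token} $(\pm,i)$ of level $i\in\{0,\dots,L\}$, or a \emph{blank} $[j]$ of hour $j\in\{-1,\dots,L\}$. With the initiator written first, the rules are
\begin{align*}
&\text{(R1)}&(\pm,i),(\mp,i)&\to[-1],[-1],\\
&\text{(R2)}&(\pm,i),[j]&\to(\pm,i+1),(\pm,i+1)&&\text{if }j>i,\\
&\text{(R3)}&[j],[j']&\to[j],[j]&&\text{if }j>j',\\
&\text{(R4)}&[j],[j]&\to[j],[j+1]&&\text{with probability $\mu$, if }0\le j<L.
\end{align*}
They conserve the signed mass, which is the sum over tokens of $\pm2^{-i}$. They never increase
\[
Q=\frac1n\sum_{\text{tokens}}4^{-\text{level}}.
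\]
The constants are
\begin{equation}\label{eq:const}
\rho=\frac1{100},\quad\eta=\frac1{50},\quad\tau=\frac{1024}\rho,\quad\mu=\frac{\rho e^{-\tau}}{16},\quad c_0=\frac{\mu\eta}{300}.
\end{equation}
The next lemma is proved in Appendix~\ref{app:B}.

\begin{lem}\label{lem:amp}
Let $1\le L\le c_0\log n$. Start with at most $\rho n$ tokens, all of level $0$, with signed mass at most $n^{9/10}$ in absolute value. Let one blank have hour $0$ and all the others hour $-1$. For large $n$, with probability at least $1-n^{-\eta/4}$, we have $Q\le2\rho4^{-L}$ at time $6\log n$.
\end{lem}

\subsection{The protocol}

Each agent has a work state and a constant amount of further memory. This memory holds the phase clock, a stage modulo $4$, a vote in $\{+,-,0\}$, and a few bits. The output is $-$ if the vote is $-$, and $+$ otherwise. There are thus at most $s_0L$ states, for a constant $s_0$, and we take $L=\lfloor s/s_0\rfloor\wedge\lfloor c_0\log n\rfloor$.

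Initially all agents are in Stage 1. Each input agent holds a token of level $0$ and a vote, both with the sign of its input. The leader holds $[-1]$ and the vote $0$. The leader changes stage at ticks. A responder moves to the next stage when the initiator is one stage ahead. A \emph{round} consists of the following four stages. Stage 2 lasts two intervals between ticks, and the others last one.
\begin{itemize}
\item \textbf{Stage 1.} On entering, an agent copies the sign of its token into its vote ($0$ for a blank). It resets its level to $0$, or its hour to $-1$.
\item \textbf{Stage 2.} Pairs of agents in this stage apply (R1)--(R4). In the second interval, the leader gives hour $0$ to the first blank responder it meets.
\item \textbf{Stage 3.} Pairs of agents in this stage apply (R2), with the condition $j>i$ replaced by $i<L$.
\item \textbf{Stage 4.} On entering, an agent with a token of level less than $L$ raises an alarm, which spreads as an epidemic. At the next tick, the leader starts a new round if it has not received the alarm. Otherwise it stops changing stage and becomes \emph{active}.
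\end{itemize}
Activity spreads as an epidemic. When two active agents meet, they apply \eqref{eq:vote} to their votes with probability $\theta=1\wedge(10C_1)^{-1}$.

\subsection{Analysis of the rounds}

Take $A$ large in (F2). Each estimate below is applied, by the strong Markov property, to the process that follows the current rules forever. This process agrees with the true one until the next tick. We conclude by a union bound over $O(\log n)$ rounds, so we never condition on the clock. By (F1) and (F2), with probability $1-o(1)$, every stage reaches all agents within time $C_1\log n$, and every alarm reaches the leader before the next tick.

Let $g$ be the signed mass at the end of Stage 1 of some round. It is also the sum of the votes. If no alarm is raised in this round, all tokens end at level $L$, and the next round starts with signed mass $2^Lg$. Since $1\le|g|\le n$ in every round, the sign of $g$ never changes and an alarm occurs within $1+(\log_2n)/L$ rounds. These take time $O(\log n+\log^2n/s)$.

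We now show that an alarm is unlikely when $|g|\le n^{9/10}$. In the first interval of Stage 2, only (R1) can act. Once all agents are in this stage, and while there are more than $\rho n$ tokens, (R1) fires at rate at least $2\rho^2n/9$. It can fire at most $n/2$ times. So, with probability $1-O(1/n)$, at most $\rho n$ tokens remain after a constant time. In the second interval, the leader meets a blank within time $2\log n$ with probability at least $1-1/n$. Lemma~\ref{lem:amp} then applies, and $Q\le2\rho4^{-L}$ for the rest of the round.

From then on there are at most $4^LnQ\le2\rho n$ tokens. Let $R\le n$ be the sum of $4^{L-i}$ over the tokens of level $i<L$. Once all agents are in Stage 3, each such token splits at rate at least $1/2$, and a split removes at least half of its contribution to $R$. Hence $\E R\le ne^{-t/4}$ after a time $t$. After time $8\log n$, we have $R=0$ with probability at least $1-1/n$, and then no alarm is raised.

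It follows that, with probability $1-o(1)$, the leader becomes active in a round where $|g|>n^{9/10}$ and $g$ has the sign of the input gap.

\subsection{The final vote}

By symmetry assume $g>n^{9/10}$, and count time from the activation of the leader. Let $B(t)$ be the sum of the current votes of the active agents, and $G(t)$ the sum of the votes they held when they were activated. Let $b(t)$ be the number of active agents with vote $0$. The first reactions in \eqref{eq:vote} contribute no drift to $B$, so
\[
B(t)=G(t)+M(t)+\theta\int_0^t\frac{b(u)}{n}B(u)\,du,
\]
where $M$ is a martingale with $\langle M\rangle_t\le nt$.

The agents other than the leader are activated in a uniformly random order, and their votes have a positive sum. Hoeffding's inequality for sampling without replacement \cite{Hoe} gives $\inf_tG(t)\ge-n^{3/5}$ with probability $1-o(1)$. Doob's inequality gives $|M|\le n^{3/5}$ on $[0,C_1\log n]$ with probability $1-o(1)$. On this interval, the negative part of $B$ then satisfies $B^-(t)\le2n^{3/5}+\theta\int_0^tB^-$. By Gronwall's lemma,
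\[
\theta\int_0^tB^-(u)\,du\le2n^{3/5}e^{\theta t}\le2n^{7/10}.
\]
By (F1), the last agent is activated within this interval with probability $1-o(1)$. At that time $G=g$, so $B\ge g-3n^{7/10}\ge g/2$. From then on, the votes follow \eqref{eq:vote} slowed down by the factor $\theta$. By (F3), with probability $1-o(1)$ they all equal $+$ after a further time $O(\log n)$, and they never change again. \qed

\appendix

\section{Estimates for general protocols}\label{app:A}

The constants in this appendix are absolute. In particular, they do not depend on $s$. The first lemma says that a positive exponent cannot decrease at speed larger than $2$. It plays the role of the lemma on continuity of the exponent in \cite[Appendix B]{CMT}.

\begin{lem}[Persistence]\label{lem:cont}
If $x_a\ge1$ and $t\ge0$, then
\[
\P_x\Big(\min_{u\le t}X_a(u)<\tfrac12x_ae^{-2t}\Big)\le\frac{8e^{2t}}{x_a}.
\]
\end{lem}

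\begin{proof}
Let $I$ count the agents initially in state $a$ that have no interaction in $[0,t]$. Then $X_a\ge I$ on $[0,t]$. One agent has no interaction with probability $q=e^{-2(n-1)t/n}\ge e^{-2t}$, and two given agents have none with probability $q^2e^{2t/n}$. So $\E I=x_aq$ and $\operatorname{Var}I\le x_aq+x_a^2q^2(e^{2t/n}-1)$. By Chebyshev's inequality,
\[
\P(I<x_aq/2)\le\frac4{x_aq}+4(e^{2t/n}-1).
\]
By convexity, $e^{2t/n}-1\le e^{2t}/n\le e^{2t}/x_a$, and the lemma follows.
\end{proof}

\begin{lem}[Constant difference]\label{lem:shift}
Let $D\in\mathbb Z^S$ have zero sum, and let $x_a\ge h$ for all $a\in\supp D$. Let $t\ge0$, and assume that $m:=he^{-2t}/2\ge4|D|$. Put
\[
\Gamma=\{y\in E_n:y_a\ge m\text{ for all }a\in\supp D\},\qquad\Omega=\{X(u)\in\Gamma\text{ for all }u\le t\}.
\]
Then $\P_x(\Omega^c)\le4|D|/m$ and, for every $\varphi:E_n\to[0,1]$,
\[
\big|P_t\varphi(x+D)-\E_x[\varphi(X(t)+D);\Omega]\big|\le C|D|\sqrt{\frac{1+t}m}.
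\]
\end{lem}

\begin{proof}
We may assume $D\ne0$, so that $m\ge8$ and $|D_a|\le m/8$ for all $a$. The bound on $\P_x(\Omega^c)$ follows from Lemma~\ref{lem:cont}.

Let $\widetilde X$ start from $x$, with the same reactions as $X$ but with rates $\widetilde\lambda_r(y)=\lambda_r(y+D)$ for $y\in\Gamma$, and $\widetilde\lambda_r(y)=\lambda_r(y)$ otherwise. If $y\in\Gamma$ and $r$ has reactants $a,b$, then
\[
\widetilde\lambda_r(y)=\lambda_r(y)\Big(1+\frac{D_a}{y_a}\Big)\Big(1+\frac{D_b}{y_b-\ind_{a=b}}\Big).
\]
Here a fraction with zero numerator is read as $0$, and both fractions are at most $1/7$ in absolute value. The reactions with a given first reactant $a$ have total rate at most $y_a$, and likewise for the second reactant. Therefore
\[
\sum_r\frac{(\lambda_r-\widetilde\lambda_r)^2}{\widetilde\lambda_r}(y)\le C\sum_{a\in\supp D}\frac{D_a^2}{y_a}\le\frac{C|D|^2}m,
\]
where terms with $\lambda_r=\widetilde\lambda_r=0$ are omitted.

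By the likelihood ratio formula for point processes \cite{Bre}, the relative entropy of the law of the firings of $X$ on $[0,t]$ with respect to that of $\widetilde X$ is
\[
\E_x\int_0^t\sum_r\Big(\lambda_r\log\frac{\lambda_r}{\widetilde\lambda_r}-\lambda_r+\widetilde\lambda_r\Big)(X(u))\,du\le\frac{Ct|D|^2}m,
\]
where we used $\log v\le v-1$. By Pinsker's inequality, the two laws are at total variation distance $\kappa\le C|D|\sqrt{t/m}$.

Until $\widetilde X$ leaves $\Gamma$, the process $\widetilde X+D$ evolves as the protocol started from $x+D$. The quantity to be estimated is therefore at most $\P_x(\Omega^c)+2\kappa$.
\end{proof}

The last lemma is an integration by parts with respect to the firing times of one reaction, in the spirit of the calculus of variations for jump processes \cite{Bis}.

\begin{lem}[A fast reaction is forgotten]\label{lem:forget}
Assume that $\lambda_r(x)\ge m>0$ and that both products of $r$ have at least $m$ agents in $x$. Then, for all $t\ge1$ and $\varphi:E_n\to[0,1]$,
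\[
|P_t\varphi(x+\zeta_r)-P_t\varphi(x)|\le C/\sqrt m .
\]
\end{lem}

\begin{proof}
By the semigroup property we may take $t=1$. We may also assume that $m$ exceeds a large absolute constant. The reactants of $r$ have at least $m$ agents too. Let $\sigma$ be the first time at which a reactant or product of $r$ falls below $e^{-2}/2$ times its initial size. By Lemma~\ref{lem:cont}, $\P_x(\sigma\le1)\le C/m$. Before $\sigma$ we have $\lambda_r(X)\ge m/C$. Define
\[
N=\sum_u\frac1{\lambda_r(X(u-))},
\]
where the sum runs over the firing times $u\le\sigma\wedge1$ of $r$. Then $N-\sigma\wedge1$ is the terminal value of a centered martingale, with variance
\[
\E_x\int_0^{\sigma\wedge1}\frac{du}{\lambda_r(X(u))}\le\frac Cm .
\]
Hence $\E_x|N-1|\le C/\sqrt m$, and $\E_x[N\varphi(X(1))]$ is within $C/\sqrt m$ of $P_1\varphi(x)$.

On the other hand, the Markov property at the firing times and the compensation formula give
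\[
\E_x[N\varphi(X(1))]=\int_0^1\E_x\big[P_{1-u}\varphi(X(u)+\zeta_r);\,\sigma>u\big]\,du .
\]
Apply Lemma~\ref{lem:shift} at time $u$, with $D=\zeta_r$, $h=m$ and the function $P_{1-u}\varphi$. The event $\Omega$ of that lemma and the event $\{\sigma>u\}$ both have probability at least $1-C/m$. So the integrand is within $C/\sqrt m$ of $P_uP_{1-u}\varphi(x+\zeta_r)=P_1\varphi(x+\zeta_r)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:amp}}\label{app:B}

We first follow the process until the blanks of hour at least $0$ reach exponent $1-\eta$. We then compare it with a dynamical system. Set
\[
H=\tfrac54\eta\log n+40L/\mu .
\]
By \eqref{eq:const}, $H\le\frac75\eta\log n$ and $4^L\le n^{\eta/2}$.

\medskip\noindent\textbf{Step 1. Initial growth.}
Let $Y$ count the blanks of hour at least $0$, let $V$ count those of hour at least $1$, and let $U$ count the firings of (R2). Let $\sigma$ be the first time at which
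\[
Y\ge n^{1-\eta},\quad\text{or}\quad V>n^{-\eta/2}Y,\quad\text{or}\quad U>n^{1-\eta/2},
\]
and set $\sigma=5\log n$ if none of these occurs earlier.

Before $\sigma$, at least $0.9n$ agents are in state $[-1]$. So $Y$ increases at rate at least $0.9Y$. It decreases at rate at most $V\le n^{-\eta/2}Y$, which vanishes when $Y=1$. The drift of $1/Y$ is thus at most $-0.4/Y$, and $e^{0.4t}/Y(t)$ stopped at $\sigma$ is a supermartingale. As $Y\le n$, we get $\P(\sigma=5\log n)\le1/n$.

When $Y$ increases, the new blank copies the hour of a uniformly chosen blank among the $Y$ existing ones. These jumps give $V/Y$ no drift. Rule (R2) cannot increase $V/Y$. Interactions between two of the $Y$ blanks occur at rate at most $Y^2/n$ and increase $V/Y$ by at most $1/Y$. Hence
\[
\E[V(\sigma)/Y(\sigma)]\le5n^{-\eta}\log n,\qquad\E U(\sigma)\le5n^{1-\eta}\log n,
\]
the second bound because (R2) fires at rate at most $V\le Y$. By Markov's inequality, with probability at least $1-n^{-\eta/3}$,
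\begin{equation}\label{eq:ign}
Y(\sigma)=\lceil n^{1-\eta}\rceil,\qquad V(\sigma)\le2n^{1-3\eta/2},\qquad U(\sigma)\le n^{1-\eta/2}.
\end{equation}

\medskip\noindent\textbf{Step 2. The dynamical system.}
Assume \eqref{eq:ign}, and solve the mean-field equation from the frequencies at time $\sigma$, taken as the new origin of time. Let $z_i$ be the frequency of tokens of level $i$, and $g_i$ the frequency of $(+,i)$ minus that of $(-,i)$. Let $y_j$ be the frequency of blanks of hour at least $j$, for $0\le j\le L$. Put $Z=\sum_iz_i$ and $Z_{>j}=\sum_{i>j}z_i$. With $y_{L+1}=z_{-1}=g_{-1}=0$, the equations are
\begin{align*}
\dot z_i&=-(z_i^2-g_i^2)-z_iy_{i+1}+2z_{i-1}y_i,\\
\dot g_i&=-g_iy_{i+1}+2g_{i-1}y_i,\\
\dot y_j&=y_j(1-Z-y_j)+\mu(y_{j-1}-y_j)^2\ind_{j\ge1}-\sum_iz_i\,y_{j\vee(i+1)}.
\end{align*}
In this step $Q=\sum_i4^{-i}z_i$, so that
\begin{equation}\label{eq:Q}
\dot Q=-\sum_i4^{-i}(z_i^2-g_i^2)-\frac12\sum_i4^{-i}z_iy_{i+1},
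\end{equation}
and every term in both sums is nonnegative. For large $n$, \eqref{eq:ign} gives
\[
Q(0)\le\rho,\qquad Z_{>0}(0)\le\mu,\qquad n^{-\eta}\le y_0(0)<\tfrac1{10},\qquad e^Hy_1(0)\le\mu .
\]
The sum $\sum_i2^{-i}|g_i|$ is nonincreasing. Its initial value is at most $n^{-1/10}+2U(\sigma)/n\le3n^{-\eta/2}$. Hence $|g_i|\le3n^{-\eta/4}\le\rho/32$ at all times.

Let $t_j$ be the first time at which $y_j=1/10$, so that $t_0\le t_1\le\cdots$. Let $H^*$ be the minimum of $H$ and the first time at which $Z=1/20$. On $[0,H^*]$ we have
\begin{equation}\label{eq:grow}
\dot y_j\ge0.8\,y_j+\mu(y_{j-1}-y_j)^2\ind_{j\ge1}\qquad\text{whenever }y_j\le1/10 .
\end{equation}
So $y_j\ge1/10$ on $[t_j,H^*]$, and
\begin{equation}\label{eq:back}
y_j(u)\le y_j(t)\,e^{-0.8(t-u)}\qquad\text{for }u\le t\le t_j\wedge H^* .
\end{equation}
Also $\dot Z_{>j}\le2Zy_{j+1}\le y_{j+1}/10$ on $[0,H^*]$. With \eqref{eq:back}, this gives, for $j<L$,
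\begin{equation}\label{eq:ahead}
Z_{>j}(t)\le\mu+y_{j+1}(t)/8\qquad\text{for }t\le t_{j+1}\wedge H^* .
\end{equation}

We prove by induction on $j\in\{0,\dots,L\}$ that
\begin{equation}\label{eq:ind}
t_j\le H^*,\qquad t_j\le\tfrac54\eta\log n+40j/\mu,\qquad4^jQ(t_j)\le\rho .
\end{equation}
On $[0,t_0\wedge H^*]$, \eqref{eq:ahead} gives $Z\le Q+Z_{>0}\le\rho+\mu+1/80<1/20$. Hence $t_0\wedge H^*=t_0\wedge H$. By \eqref{eq:back} and $y_0(0)\ge n^{-\eta}$, this time is at most $\frac54\eta\log n<H$. This proves \eqref{eq:ind} for $j=0$.

Assume \eqref{eq:ind} for some $j<L$. On $[t_j,t_{j+1}\wedge H^*]$ we have, in the same way, $Z\le4^jQ+Z_{>j}<1/20$. So $t_{j+1}\wedge H^*=t_{j+1}\wedge H$. On this interval $y_j\ge1/10$, and \eqref{eq:grow} gives $\dot y_{j+1}\ge\mu/400$. Therefore $t_{j+1}\le t_j+40/\mu\le H$, which proves the first two claims for $j+1$.

For the third claim, we use $\dot y_{j+1}\le y_{j+1}+\mu y_j^2$ and \eqref{eq:back}. For $t\in[t_j,H]$,
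\[
y_{j+1}(t)\le e^Hy_1(0)+\mu\int_0^{t_j}e^{t-u}\,\frac{e^{-1.6(t_j-u)}}{100}\,du+\mu\int_{t_j}^te^{t-u}\,du\le3\mu e^{t-t_j}.
\]
Since $3\mu e^\tau=3\rho/16<1/10$, we have $t_{j+1}>t_j+\tau$. By \eqref{eq:ahead}, $Z_{>j}\le\rho/8$ on $[t_j,t_j+\tau]$. Put $q=4^jQ$ and $q_-=\sum_{i<j}4^{j-i}z_i$. On this interval $y_{i+1}\ge1/10$ for all $i<j$, so \eqref{eq:Q} gives
\[
\dot q\le-(z_j^2-g_j^2)-q_-/20,\qquad q\le q_-+z_j+\rho/8 .
\]
While $q\ge\rho/4$, one of $z_j$ and $q_-$ is at least $\rho/16$, and therefore $\dot q\le-(\rho/32)^2=-\rho/\tau$. As $q(t_j)\le\rho$, we obtain $q(t_j+\tau)\le\rho/4$. Since $Q$ is nonincreasing, $4^{j+1}Q(t_{j+1})\le\rho$. The induction is complete, and it shows that $Q(H)\le\rho4^{-L}$.

\medskip\noindent\textbf{Step 3. Comparison.}
We use the classical argument of \cite[Chapter 11]{EK}, keeping track of the constants. The vector $\xi(t)=X(\sigma+t)/n$ of the $3L+4$ frequencies satisfies
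\[
\xi(t)=\xi(0)+\int_0^tF(\xi(u))\,du+M(t)+O(t/n),\qquad F(\xi)=\sum_{r=(a,b,a',b')}p_r\,\xi_a\xi_b\,\zeta_r,
\]
where $M$ is a martingale. The mean-field drift $F$ is $8$-Lipschitz for the $\ell^1$ norm on the simplex. Each coordinate of $M(H)$ has variance at most $4H/n$. By Doob's inequality, $\sup_{t\le H}|M(t)|\le n^{-1/3}$ with probability at least $1-n^{-1/4}$. By Gronwall's lemma, the distance from $\xi(H)$ to the solution of Step~2 is then at most
\[
2n^{-1/3}e^{8H}\le2n^{-1/3+56\eta/5}\le n^{-1/10}\le\rho4^{-L}.
\]
So the stochastic process satisfies $Q\le2\rho4^{-L}$ at time $\sigma+H\le6\log n$. Since $Q$ is nonincreasing, the lemma follows. \qed

\end{document}
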